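\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Isom}{\operatorname{Isom}}

\title{Growth and Amenability in Nonpositive Curvature\\ without a Lower Curvature Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an amenable group acting with finite point stabilizers on a complete ${\rm CAT}(0)$ space of finite dimension is elementary amenable. In particular no group of intermediate growth has such an action, and an amenable fundamental group of a complete nonpositively curved manifold is virtually solvable. We assume no cocompactness, semisimplicity, local compactness or lower curvature bound. As consequences we obtain a Margulis lemma for cusps under the sole hypothesis of finite entropy, and a finitary growth theorem which is uniform over all spaces of a given dimension.
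\end{abstract}

\tableofcontents

\section{Introduction and definitions}

It has been known for a long time that nonpositive curvature leaves little room for small fundamental groups. The following statement goes back to Avez \cite{Av} for subexponential growth. The amenable case was treated by Zimmer, Anderson \cite{An} and Burger--Schroeder \cite{BS}, and was extended to singular spaces by Adams and Ballmann \cite{AB}.

\begin{theorem}\label{classical}
A closed manifold of nonpositive sectional curvature with amenable fundamental group is flat.
\end{theorem}

For open manifolds, nilpotent and solvable groups also occur. It is natural to ask whether there are any others, that is, to ask the problems of Milnor and of Day in nonpositive curvature:
\begin{quote}
\emph{Can a group of intermediate growth, or an amenable group which is not elementary amenable, act properly on a Hadamard manifold, or on a complete ${\rm CAT}(0)$ space of finite dimension?}
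\end{quote}
Such groups exist by the work of Grigorchuk \cite{Gri}. The difficulty is that a group may fix a point at infinity and have displacements which tend to zero in that direction. If the curvature is bounded below, the Margulis lemma applies to such a group. Otherwise it does not, and little is known (see the survey \cite{Be}). To our knowledge the question was open even for complete manifolds of curvature $\le-1$. We answer it negatively.

Our results echo the principle of Besson, Courtois, Gallot and Sambusetti \cite{BCGS1,BCGS2}: in the presence of convexity, a bound on the entropy can replace the lower curvature bound.

\begin{defi}
The \emph{entropy} of a group generated by a finite symmetric set $S\ni1$ is $\Ent(\Gamma,S)=\lim\frac1m\ln\#S^m$. If it is zero, $\Gamma$ has \emph{subexponential growth} and is then amenable. The entropy of an isometric action on a space $X$ is
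$$\Ent(\Gamma,X)=\liminf_{R\to\infty}\tfrac1R\ln\#\{g\in\Gamma: d(x,gx)\le R\}.$$
\end{defi}

The \emph{elementary amenable} groups form the smallest class which contains finite and abelian groups and is closed under subgroups, quotients, extensions and directed unions. The \emph{dimension} of a ${\rm CAT}(0)$ space is the supremum of the covering dimensions of its compact subsets \cite{Kl}. Our main result is the following (see Theorem \ref{ultra}).

\begin{theorem}\label{main}
Let $\Gamma$ be an amenable group acting on a complete ${\rm CAT}(0)$ space of finite dimension. If all point stabilizers are elementary amenable (for instance finite), then $\Gamma$ is elementary amenable. If moreover $\Gamma$ is finitely generated of subexponential growth, then it is virtually nilpotent.
\end{theorem}

\begin{corollary}\label{manifolds}
Let $M$ be a complete Riemannian $n$-manifold of nonpositive sectional curvature. Every amenable subgroup of $\pi_1(M)$ is virtually solvable, of Hirsch length at most $n$.
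\end{corollary}

The next statement is a Margulis lemma for cusps, with finite entropy in place of a curvature bound.

\begin{corollary}\label{margulis}
Let $\Gamma$ act on a complete ${\rm CAT}(0)$ space $X$ of finite dimension, with $\Ent(\Gamma,X)<\infty$. Every finite set $S\subset\Gamma$ such that $\inf_x\max_{s\in S}d(x,sx)=0$ generates a virtually nilpotent group.
\end{corollary}

For free actions it is enough to look at finitely many balls, whose number depends neither on the group nor on the space.

\begin{theorem}\label{finitary}
Given $n$ and a function $v$ with $v(m)^{1/m}\to1$, there is an integer $m_0(n,v)$ with the following property. Let $\Gamma$ act freely on a complete ${\rm CAT}(0)$ space of dimension $\le n$, and let $S\ni1$ be a symmetric generating set with $\#S^m\le v(m)$ for $1\le m\le m_0(n,v)$. Then $\Gamma$ is virtually nilpotent.
\end{theorem}

This is weaker than uniform exponential growth, which we do not prove.

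Let us compare with earlier results. Caprace and Lytchak \cite{CL} proved that, in finite dimension, an amenable group preserves a flat or fixes a point at infinity. This is our starting point, but it gives no algebraic information on a group with almost fixed points. Caprace and Monod \cite{CM} describe closed amenable subgroups when the space is proper and has a cocompact isometry group. The closest works are those of Izeki and Karlsson \cite{IK} and of Hou, Izeki, Ji, Karlsson and Wu \cite{HIJKW}, who rescale around almost fixed points to obtain fixed point theorems, notably for torsion groups. For a finitely generated amenable group with no fixed point, their method gives a subgroup of finite index which maps onto $\Z$. This does not exclude intermediate growth: the group of Grigorchuk and Mach\`\i\ \cite{GM} is left orderable, so all its nontrivial finitely generated subgroups map onto $\Z$ \cite{Mo}. One can pass to the kernel and rescale again, and the problem is to show that this process stops.

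Our argument for this resembles in outline the scheme of \cite{BCGS2}. There, convexity and the entropy bound give a doubling inequality, so that the isometries of small displacement form an approximate group, to which the theorem of Breuillard, Green and Tao \cite{BGT} applies. Here, if the process did not stop, convexity and amenability would force the orbits to be Euclidean, of bounded dimension, at all the scales that occur (Section \ref{geometry}). The isometries of small displacement then form an approximate group in a metric sense only, so \cite{BGT} cannot be quoted. We use instead the mechanism behind it, Gleason's commutator estimate \cite{Gl}, to construct an adjoint representation, and we conclude with the Nullstellensatz (Section \ref{approx}). The use of short isometries as a basis comes from Gromov \cite{Gro}, the barycentric charts come from Kleiner \cite{Kl}, and the penalization in Proposition \ref{base} is of Ekeland type.

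Section \ref{reduction} reduces Theorem \ref{main} to a statement on chains of subgroups. The consequences are proved in Section \ref{conseq}, and Section \ref{examples} discusses the hypotheses. The facts we use on ${\rm CAT}(0)$ spaces are listed as (A1)--(A4) in the Appendix.

\begin{notation}
All actions are by isometries, and $[g,h]=ghg^{-1}h^{-1}$. A \emph{$k$-flat} is a subset isometric to $\R^k$, with $k\ge0$. The standard basis of a Euclidean space is denoted by $(e_i)$.
\end{notation}

\section{Reduction to chains of subgroups}\label{reduction}

\emph{We have to compare infinitely many scales at once, so we work in an ultraproduct. In this section we fix the conventions and isolate the statement to be proved.}

\subsection{Ultraproducts}

Fix a non-principal ultrafilter $\omega$ on $\mathbf N$ and complete ${\rm CAT}(0)$ spaces $X_i$ of dimension $\le n$. The group $\I=\prod\Isom(X_i)/\omega$ acts on $\X=\prod X_i/\omega$ and preserves a distance with values in ${}^*\R=\R^{\mathbf N}/\omega$. An object is \emph{internal} if it is an ultraproduct of ordinary objects. Minimization and induction over ${}^*\mathbf N$ are applied to internal objects factor by factor.

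We write $a=O(b)$ if $|a|\le Cb$ for some real $C$, and $a=o(b)$ if this holds for every real $C>0$. We write $a\asymp b$ if $a=O(b)$ and $b=O(a)$, and $a\approx b$ if $a-b=o(1)$. Two standard principles will be used throughout.
\begin{itemize}
\item \emph{Saturation.} Countably many internal conditions have a common solution as soon as any finitely many of them do.
\item \emph{Uniformity.} If each member of an internal family of numbers is $o(1)$, or $O(1)$, then so is the supremum of their absolute values. Thus error terms may be summed along internal sequences.
\end{itemize}

For $x\in\X$ and $0<r\in{}^*\R$, the \emph{limit} $X(x,r)$ consists of the points at distance $O(r)$ from $x$, modulo distance $o(r)$, with the standard part of $d/r$ as metric. It is a complete ${\rm CAT}(0)$ space of dimension $\le n$ by (A1). A subgroup of $\I$ acts on it if each of its elements moves $x$ by $O(r)$.

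\subsection{Linear residuals}

Put $n'=(n+1)^2$. For a finitely generated group $L$, let $R(L)$ be the intersection of the kernels of all homomorphisms $L\to\GL_{n'}(\C)$. It acts trivially in every isometric action of $L$ on $\R^k$ with $k\le n$.

\begin{lemma}\label{null}
\begin{itemize}
\item[(i)] For $g\in R(L)$ there is an integer $N\ge1$ such that, for every commutative $\R$-algebra $B$, every $d\le n'$ and every homomorphism $\rho:L\to\GL_d(B)$, each entry of $\rho(g)-1$ has zero $N$-th power.
\item[(ii)] If $L$ is amenable, then $L/R(L)$ is virtually solvable.
\end{itemize}
\end{lemma}

\begin{proof}
We may take $d=n'$. There is a universal representation $\rho_0:L\to\GL_{n'}(B_0)$, where $B_0$ is the $\R$-algebra generated by the matrix entries of a finite symmetric generating set, subject to the relations of $L$. By the Nullstellensatz, $g\in R(L)$ if and only if the entries of $\rho_0(g)-1$ are nilpotent. This proves (i). It also shows that $L/R(L)$ embeds in $\GL_{n'}$ of the reduced ring of $B_0$, which embeds in a finite product of fields of characteristic zero. The Tits alternative \cite{Ti} gives (ii).
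\end{proof}

The following theorem is proved in Sections \ref{geometry} and \ref{approx}.

\begin{theorem}\label{chain}
Let $H_0\supset H_1\supset\cdots$ be finitely generated amenable subgroups of $\I$ such that $H_{m+1}\subset[R(H_m),R(H_m)]$ for all $m$. Then some $H_m$ fixes a point of $\X$.
\end{theorem}

\begin{theorem}\label{ultra}
Let $\Gamma\subset\I$ be amenable. If every finitely generated subgroup of $\Gamma$ which fixes a point of $\X$ is elementary amenable, then so is $\Gamma$.
\end{theorem}

\begin{proof}
A group which is not elementary amenable has a finitely generated subgroup $L$ which is not elementary amenable. If $L$ is amenable, Lemma \ref{null} (ii) shows that $[R(L),R(L)]$ is not elementary amenable either. So, if the conclusion failed, we would obtain a chain as in Theorem \ref{chain} with no elementary amenable term. One of its terms fixes a point, a contradiction.
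\end{proof}

\section{Euclidean geometry at small scales}\label{geometry}

\emph{Until the end of Section \ref{approx} we fix a chain as in Theorem \ref{chain}, and suppose that no $H_m$ fixes a point. We choose a fixed flat of maximal dimension, and show that near suitable points all the groups $H_m$ move only along this flat.}

\subsection{A maximal fixed flat}

Let $A_m$ be a finite symmetric generating set of $H_m$. We say that a countable group $L\subset\I$ \emph{fixes $\R^l$} if it acts on some limit $X(x,r)$ and fixes an $l$-flat pointwise. This forces $l\le n$, is invariant under conjugation, and always holds for $l=0$ (take $r$ very large).

By saturation, $L$ fixes $\R^l$ as soon as the following holds: for all finite $\Phi\subset\R^l$ and $A\subset L$ and all real $\varepsilon>0$, there are a scale $r$ and a map $\Phi\to(\X,d/r)$ which distorts distances by at most $\varepsilon$, and whose image points are moved by at most $\varepsilon$ under $A$. Hence it is enough that $L$ fix pointwise a Euclidean $l$-ball in a space obtained from a limit by passing finitely many times to invariant closed convex subsets and to pointed ultralimits.

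Let $k$ be the largest integer such that some $H_m$ fixes $\R^k$. After dropping finitely many terms and rescaling the $X_i$, we may assume that $H:=H_0$ fixes pointwise a flat $F=\R^k$ of $X(x,1)$. A \emph{lift} of $u\in F$ is a point of $\X$ which represents $u$. Elements of $H$ move lifts by $o(1)$.

\begin{lemma}\label{transverse}
Let $L\subset H$ act on a limit and preserve a closed convex subset $\R^k\times Y$, acting factorwise and by translations on $\R^k$. Suppose that $L$ contains a conjugate $L'$ of some $H_m$. Then $L$ fixes a point of $Y$, and this is the only point of $Y$ fixed by $L'$.
\end{lemma}

\begin{proof}
Let $K\subset R(L')$ be the corresponding conjugate of $H_{m+1}$. It does not fix $\R^{k+1}$.

Suppose that $L$ fixes the endpoint of a ray $c$ of $Y$. Each element has bounded displacement along $c$. So $L$ acts on the ultralimit of $(Y,c(i))$, with bounded displacement along the limit line. By (A3), it preserves there a convex subset $\R\times Y_1$ and translates its first factor. Repeat this with $Y_1$ as long as there is a fixed point at infinity. By (A1) the process stops, and gives a product $\R^{k+j}\times Y_j$ with $j\ge0$ and $Y_0=Y$. By (A2), $L$ preserves a flat $F'\subset Y_j$.

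The group $K$ fixes the flat $\R^{k+j}\times F'$ pointwise. Hence $j=0$ and $F'$ is a point. Finally, if $L'$ fixed two points of $Y$, then $K$ would fix pointwise the product of $\R^k$ with a segment, which is impossible.
\end{proof}

\subsection{Regular points}

If $y$ lifts $u$ and $z,z'$ lift the same point $u'\ne u$, then $\angle_y(z,z')\approx0$ by comparison. So the following notion does not depend on the choice of lifts and is invariant under $H$.

\begin{defi}
Let $u\in F$ and let $z_i^\pm$ be lifts of $u\pm e_i$, $1\le i\le k$. A lift $y$ of $u$ is \emph{regular} if $\angle_y(z_i^+,z_i^-)\approx\pi$ for all $i$. We put $f_u=\sum_{i,\pm}d(\cdot,z_i^\pm)$.
\end{defi}

\begin{lemma}\label{slope}
A lift $y$ of $u$ is regular if and only if there is $\eta=o(1)$ such that $f_u(y')\ge f_u(y)-\eta\,d(y,y')$ for all $y'\in\X$. It is also regular if it minimizes a function $\sum_{i,\pm}c_i^\pm d(\cdot,z_i^\pm)^2$ with $c_i^\pm\approx1$.
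\end{lemma}

\begin{proof}
The derivative of $f_u$ at $y$ towards $y'$ is $-\sum\cos\angle_y(y',z_i^\pm)$. If $y$ is regular, the two angles of index $i$ have sum at least $\pi-o(1)$. So the derivative is at least $-o(1)$, and convexity gives the inequality.

Conversely, differentiate towards $z_i^+$. For $j\neq i$ the angles $\angle_y(z_i^+,z_j^\pm)$ are at most $\pi/2+o(1)$ by comparison. Hence $1+\cos\angle_y(z_i^+,z_i^-)\le o(1)$. The same computation proves the last assertion.
\end{proof}

\begin{lemma}\label{split}
Let $y$ be a regular lift of $u$ and let $0<r=o(1)$. In $X(y,r)$, the geodesics $[y,z_i^\pm]$ give the coordinate axes of a $k$-flat $F_y$. Let $P_y=\R^k\times Y$ be its parallel set.
\begin{itemize}
\item[(i)] Let $z$ lift $u'\ne u$, and let $\mathbf n$ be the unit vector from $u$ towards $u'$. If $y'$ represents a point of $P_y$ with first coordinate $v$, then
$$d(z,y')-d(z,y)=-r\langle v,\mathbf n\rangle+o(r).$$
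\item[(ii)] A regular point at distance $O(r)$ from $y$ represents a point of $P_y$.
\item[(iii)] An element of $H$ which moves $y$ by $O(r)$ preserves $P_y$, acts factorwise, and translates $\R^k$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $z$ as in (i). The comparison angles at scale $r$ between $[y,z]$ and $[y,z_i^\pm]$ are at least the angles at $y$. Up to $o(1)$, they are at most the Euclidean angles between $\mathbf n$ and $\pm e_i$. The two lower bounds have sum at least $\pi-o(1)$, and the two upper bounds have sum $\pi$. So all these inequalities are equalities up to $o(1)$.

Thus $[y,z_i^+]$ and $[y,z_i^-]$ give a line $\ell_i$ in $X(y,r)$, and $[y,z]$ gives a ray $c$ such that
$$d(c(s),\ell_i(t))^2=s^2+t^2-2st\langle\mathbf n,e_i\rangle\qquad(s\ge0,\ t\in\R).$$
The two Busemann functions of $\ell_i$ take the values $\mp s\langle\mathbf n,e_i\rangle$ at $c(s)$. By (A3), $c$ lies in the parallel set of $\ell_i$. In particular, for $j\ne i$, the line $\ell_j$ lies in the cross-section of this parallel set through $y$. Splitting off $\ell_1,\dots,\ell_k$ in turn, we find that the intersection of their parallel sets is a product $P_y=\R^k\times Y$. The $\R^k$-coordinate of $c(s)$ is $s\mathbf n$, so $c\subset F_y$.

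The function induced by $(d(z,\cdot)-d(z,y))/r$ is convex, $1$-Lipschitz, and equal to $-s$ at $c(s)$. So it equals $-s$ on the whole line of $F_y$ which extends $c$. Being $1$-Lipschitz, it lies between the Busemann function of one end of this line and the opposite of that of the other end. Both equal $-\langle v,\mathbf n\rangle$ on $P_y$, which proves (i).

If $y'$ is regular and $d(y,y')=O(r)$, convexity of the distance shows that the axes of $F_{y'}$ are parallel to those of $F_y$, with the same orientations. This proves (ii). For $y'=gy$, it shows that $g$ has bounded displacement on the axes, hence on their convex hull $F_y$. Then (A3) gives (iii).
\end{proof}

\subsection{Choice of base points}

\begin{prop}\label{base}
We have $k\ge1$. For every nonempty finite set $U\subset F$ there are regular lifts $p_u$, $u\in U$, such that the positive infinitesimals
$$\delta_m=\max_{a\in A_m}\sum_{u\in U}d(p_u,ap_u)$$
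satisfy $\delta_{m+1}=o(\delta_m)$ for all $m$.
\end{prop}

\begin{proof}
For tuples $p,p'\in\X^U$ put
$$d(p,p')=\sum_ud(p_u,p'_u),\qquad f(p)=\sum_uf_u(p_u),\qquad D_m(p)=\max_{a\in A_m}d(p,ap).$$
These functions are convex on the ${\rm CAT}(0)$ product, and $D_m$ is positive and $2$-Lipschitz. Let $\Omega$ be a product of balls of radius $1/2$ around lifts of the points $u$. For $g\in H$, the first variation formula shows that $f\circ g-f$ is $o(1)$-Lipschitz on $\Omega$, since $z_i^\pm$ and $g^{-1}z_i^\pm$ are seen under an infinitesimal angle. By saturation, one Lipschitz constant $\beta=o(1)$ works for all $g\in H$.

\medskip
\noindent\textbf{Claim.} \emph{Let $p'$ be a tuple of lifts and let $r,\eta$ be positive infinitesimals such that}
\begin{equation}\label{almost}
D_m(p')=o(r),\qquad f(p)\ge f(p')-\eta\,(r+d(p,p'))\quad\text{for all }p.
\end{equation}
\emph{Then there is a tuple $p$ of regular lifts with $d(p,p')=o(r)$ such that, for some $u$, the group $H_m$ has unbounded orbits in $X(p_u,D_m(p))$.}

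\medskip
Increase $\eta$ so that $\beta\le\eta$ and $D_m(p')\le\eta r$, and put $\lambda=\eta^{1/3}$. The internal function
$$\Psi=f+\lambda D_m+\lambda^2d(\cdot,p')$$
is continuous, convex and coercive, so it attains its minimum at some $p$. From $\Psi(p)\le\Psi(p')$ we get $(\lambda^2-\eta)\,d(p,p')\le2\eta r$, so $d(p,p')=o(r)$. By minimality,
\begin{equation}\label{ekeland}
f(p'')\ge f(p)-3\lambda\,d(p,p'')\qquad\text{for all }p''.
\end{equation}
Hence each $p_u$ is regular by Lemma \ref{slope}.

Put $\varepsilon=D_m(p)$ and suppose that $H_m$ has bounded orbits in $\prod_uX(p_u,\varepsilon)$. For $g\in H_m$ let $\chi(g)=(f(gp)-f(p))/(\lambda\varepsilon)$. Then
$$\chi(gh)-\chi(g)-\chi(h)=O(\beta/\lambda)=o(1),$$
and by \eqref{ekeland} $\chi$ is bounded below by a real constant. So $\chi$ is finite and its standard part is a bounded homomorphism to $\R$, which must vanish. By convexity, $f(p'')\le f(p)+o(\lambda\varepsilon)$ for every $p''$ obtained from the orbit $H_mp$ by finitely many geodesic interpolations.

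In the limit, these points are dense in the closed convex hull of the orbit, which contains a fixed point by (A4). So one of them satisfies $D_m(p'')\le\varepsilon/2$, and then
$$\Psi(p'')-\Psi(p)\le o(\lambda\varepsilon)-\lambda\varepsilon/2+O(\lambda^2\varepsilon)<0.$$
This contradiction proves the Claim.

\medskip
We now construct tuples $p^m$, and put $\varepsilon_m=D_m(p^m)$. Any tuple of lifts minimizes $f$ up to $o(1)$, by the triangle inequality. So it satisfies \eqref{almost} for $m=0$ and suitable $r,\eta$, and the Claim gives $p^0$.

Suppose that $p^m$ has been given by the Claim. In each $X(p^m_u,\varepsilon_m)$, the group $H_m$ preserves the parallel set $\R^k\times Y_u$ of Lemma \ref{split}, and it fixes a point $o_u\in Y_u$ by Lemma \ref{transverse}. Let $p'_u$ represent $(0,o_u)$. Commutators act trivially on $\R^k$, so $D_{m+1}(p')=o(\varepsilon_m)$. By Lemma \ref{split} (i), $f(p')=f(p^m)+o(\varepsilon_m)$. Together with Lemma \ref{slope} at $p^m$, this gives \eqref{almost} for $m+1$ and $r=\varepsilon_m$. The Claim yields $p^{m+1}$ with
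$$d(p^m,p^{m+1})=O(\varepsilon_m),\qquad\varepsilon_{m+1}=o(\varepsilon_m).$$

For some $u$ the orbits of $H_m$ in $X(p^m_u,\varepsilon_m)$ are unbounded. Since $o_u$ is fixed, some $a\in A_m$ translates $\R^k\times\{o_u\}$ nontrivially. Thus $k\ge1$ and $a$ has positive translation length in this limit. It follows that $D_m(p)\asymp\varepsilon_m$ whenever $d(p,p^m)=O(\varepsilon_m)$.

Finally, there are real constants $C_m$ such that $d(p^{m'},p^m)\le C_m\varepsilon_m$ for all $m'\ge m$. Regularity is a countable family of internal conditions. By saturation there is a regular tuple $p$ with $d(p,p^m)\le C_m\varepsilon_m$ for all $m$, and it has the required property.
\end{proof}

From now on we put $u_0=0$ and $u_j=3e_j$ for $1\le j\le k$, and we fix $(p_u)$ and $(\delta_m)$ as above for
$$U=\{u_j\pm e_i:\ 0\le j\le k,\ 1\le i\le k\}.$$

\begin{defi}
A number $r$ is \emph{negligible} if $|r|\le\delta_m$ for all $m$. A point of $\X$ is \emph{good} if it is regular and belongs to $gC$ for some $g\in H$, where $C$ is the internal closed convex hull of the points $p_u$.
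\end{defi}

Negligible numbers form an additive group. They are $o(r)$ for every non-negligible $r>0$, and an internal family of negligible numbers has negligible supremum. By convexity, each element of $H_m$ moves the points of $C$ by $O(\delta_m)$.

\begin{prop}\label{tangent}
Let $y,y'$ be good lifts of the same point, such that $r=d(y,y')$ is not negligible. Then, in $X(y,r)$, the point $y'$ represents a unit vector of $F_y$.
\end{prop}

\begin{proof}
Choose $m$ with $\delta_m=o(r)$. There are conjugates $L',L''$ of $H_m$ in $H$ which fix $y$ and $y'$ respectively in $X(y,r)$. By Lemma \ref{split}, the group $L=\langle L',L''\rangle$ acts on $P_y=\R^k\times Y$, and this set contains $y$ and $y'$. By Lemma \ref{transverse}, $L$ fixes a point of $Y$, which is the only fixed point of $L'$ and the only fixed point of $L''$. So $y$ and $y'$ have the same $Y$-coordinate.
\end{proof}

\section{The group of short isometries}\label{approx}

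\emph{Proposition \ref{tangent} takes the place of a Bishop--Gromov inequality. We use it to give finitely many almost additive coordinates to the isometries of small displacement. We then prove a commutator estimate and construct the adjoint representation.}

\subsection{Coordinates}

Fix $0\le j\le k$, write $p_i^\pm=p_{u_j\pm e_i}$, and define $\varphi_j:\X\to{}^*\R^k$ by
$$\varphi_j(y)=\tfrac14\big(d(y,p_i^-)^2-d(y,p_i^+)^2\big)_{1\le i\le k}.$$
This map is $O(1)$-Lipschitz on lifts of $u_j$, and induces $u\mapsto u-u_j$ on $F$.

For $w$ in the internal cube $[-\frac12,\frac12]^k$, let $y(w)\in C$ minimize $\sum_{i,\pm}(1\pm w_i)\,d(\cdot,p_i^\pm)^2$. It depends continuously on $w$. Its image in $X(x,1)$ minimizes the corresponding function, so it is the Euclidean barycentre $u_j+w/k$. Thus $k\varphi_j(y(w))\approx w$. By Brouwer's theorem, $\varphi_j(y(w))$ takes every value $\xi$ with $|\xi|\le1/(4k)$. Choose internally one such point $\sigma_j(\xi)=y(w)$ for each $\xi$, so that $\varphi_j(\sigma_j(\xi))=\xi$. If $\xi\approx0$, then $w\approx0$, and $\sigma_j(\xi)$ is a good lift of $u_j$ by Lemma \ref{slope}.

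Let $Z_j$ be the set of points at negligible distance from some $\sigma_j(\xi)$ with $\xi\approx0$. Put $q_j=\sigma_j(0)$ and $\pi_j=\sigma_j\circ\varphi_j$. For $l\ne j$ let $\mathbf n_{jl}$ be the unit vector from $u_j$ towards $u_l$. For fixed $j$ these vectors form a basis of $\R^k$. We write $\equiv$ for equality up to a negligible term.

By Proposition \ref{tangent} and Lemma \ref{split} (i), for good lifts $y,y'$ of $u_j$ and for \emph{every} lift $z$ of $u_l$ we have
\begin{align}
|\varphi_j(y')-\varphi_j(y)|&\equiv d(y,y')+o(d(y,y')),\label{bilip}\\
d(z,y')-d(z,y)&\equiv-\langle\varphi_j(y')-\varphi_j(y),\mathbf n_{jl}\rangle+o(d(y,y')).\label{fv}
\end{align}
Both formulas extend to all $y,y'\in Z_j$. By \eqref{bilip}, the distance $d(y,\pi_jy)$ is negligible when $y\in Z_j$, and also when $y$ is a good lift of $u_j$. Since $H$ preserves good lifts, it preserves $Z_j$.

Let $G\supset H$ be the group of all $g\in\I$ such that $gZ_j=Z_j$ for every $j$. Put
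$$\|g\|=\max_jd(q_j,gq_j),\qquad\theta_j(g)=\varphi_j(gq_j),\qquad\theta=(\theta_0,\dots,\theta_k).$$
These are internal functions on $\I$, and $\|\cdot\|$ is symmetric and subadditive. On $G$ it is infinitesimal. We call $g\in G$ negligible if $\|g\|$ is negligible. Otherwise $|\theta(g)|\asymp\|g\|$, by \eqref{bilip}.

\begin{lemma}\label{size}
For every $m$ we have $\max_{a\in A_m}\|a\|\asymp\delta_m$.
\end{lemma}

\begin{proof}
The upper bound holds because $q_j\in C$. Choose $a\in A_m$ and $u\in U$ with $d(p_u,ap_u)\asymp\delta_m$. The points $p_u$ and $ap_u$ are good, and the nonzero vectors $u_j-u$ span $\R^k$. By Proposition \ref{tangent} and Lemma \ref{split} (i), there is $j$ with $|d(q_j,ap_u)-d(q_j,p_u)|\asymp\delta_m$. As $d(q_j,p_u)=d(aq_j,ap_u)$, this difference is at most $\|a\|$.
\end{proof}

\begin{lemma}\label{additive}
For $g,h\in G$ and $y\in Z_j$ we have
\begin{align}
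\varphi_j(gy)-\varphi_j(y)&\equiv\theta_j(g)+o(\|g\|),\label{field}\\
\theta(gh)&\equiv\theta(g)+\theta(h)+o(\|g\|),\label{sum}\\
\theta(ghg^{-1})&\equiv\theta(h)+o(\|h\|).\label{conj}
\end{align}
\end{lemma}

\begin{proof}
Put $\xi=\varphi_j(gy)-\varphi_j(y)$. For $l\ne j$ we have
$$d(q_l,gy)-d(q_l,y)=d(gy,q_l)-d(gy,gq_l).$$
Apply \eqref{fv} in $Z_j$ on the left and in $Z_l$ on the right. We get
$$-\langle\xi,\mathbf n_{jl}\rangle+o(|\xi|)\equiv\langle\theta_l(g),\mathbf n_{lj}\rangle+o(\|g\|).$$
So, up to negligible terms, $\xi$ is $O(\|g\|)$ and is determined within $o(\|g\|)$, independently of $y$. Comparing with $y=q_j$ gives \eqref{field}. Taking $y=hq_j$ gives \eqref{sum}.

Next apply \eqref{fv} to both sides of $d(gq_l,gy')-d(gq_l,gy)=d(q_l,y')-d(q_l,y)$, for all $l\ne j$. This gives
$$\varphi_j(gy')-\varphi_j(gy)\equiv\varphi_j(y')-\varphi_j(y)+o(d(y,y'))\qquad(y,y'\in Z_j).$$
With $y=g^{-1}q_j$ and $y'=hy$, and with \eqref{field} for $h$, we obtain \eqref{conj}.
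\end{proof}

In particular, conjugation in $G$ multiplies non-negligible norms by $O(1)$, and the negligible elements form a normal subgroup.

\subsection{Commutators and long products}

Call an internal sequence $g_1,\dots,g_\ell$, with $\ell\in{}^*\mathbf N$, \emph{short} if its terms are non-negligible elements of $G$ and $\sum\|g_i\|=o(1)$. The \emph{pseudo-orbit} of $y_0\in Z_j$ is the internal sequence $y_i=\pi_j(g_iy_{i-1})$. By \eqref{field} and internal induction,
$$|\varphi_j(y_i)|\le|\varphi_j(y_0)|+2\big(|\theta(g_1)|+\dots+|\theta(g_i)|\big).$$
So all the $y_i$ are defined and lie in $Z_j$. The errors $d(g_iy_{i-1},y_i)$ have a negligible maximum $\tau$, and
\begin{equation}\label{drift}
d(g_\ell\cdots g_1y_0,y_\ell)\le\ell\tau.
\end{equation}

The next lemma is our version of Gleason's estimate.

\begin{lemma}\label{gleason}
For $g,h\in G$, either $[g,h]$ is negligible or $\|[g,h]\|=O(\|g\|^{9/10}\|h\|)$.
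\end{lemma}

\begin{proof}
Suppose that $c=[g,h]$ is not negligible. Then neither are $g$ and $h$. Choose $j\ne l$ with $|\langle\theta_j(c),\mathbf n_{jl}\rangle|\asymp\|c\|$. Put $\ell=\lfloor\|g\|^{-9/10}\rfloor$, and let $(y_i)$ be the pseudo-orbit of $q_j$ under the short sequence $g,\dots,g$ of length $\ell$. Set
$$x_i=g^{\ell-i}hy_i,\qquad z_i=g^{i+1-\ell}q_l.$$
Each $z_i$ is a lift of $u_l$, because $\ell\|g\|=o(1)$. Since $gh=chg$, formulas \eqref{fv} and \eqref{field} give
\begin{align*}
d(q_l,x_i)-d(q_l,x_{i+1})&=d(z_i,ghy_i)-d(z_i,hy_{i+1})\\
&\equiv d(z_i,c\,hgy_i)-d(z_i,hgy_i)=-\langle\theta_j(c),\mathbf n_{jl}\rangle+o(\|c\|).
\end{align*}
Summing over $0\le i<\ell$, we get $\ell\|c\|=O(d(x_0,x_\ell))$. On the other hand, by \eqref{field} and \eqref{drift},
$$d(x_0,x_\ell)\le d(hy_0,y_0)+d(g^\ell y_0,y_\ell)+d(y_\ell,hy_\ell)=O(\|h\|)+o(\ell\|c\|).$$
Hence $\|c\|=O(\|h\|/\ell)$.
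\end{proof}

The elements of $A_{m+1}$ are finite products of commutators of $H_m$. So Lemmas \ref{size} and \ref{gleason} give $\delta_{m+1}=O(\delta_m^{19/10})$. Therefore \emph{a product of two non-negligible numbers is not negligible}. Equivalently, the quotient of a negligible number by a non-negligible one is negligible.

\begin{lemma}\label{products}
The product $g$ of a short sequence belongs to $G$, and
$$\theta(g)=\sum\theta(g_i)+o\Big(\sum\|g_i\|\Big).$$
\end{lemma}

\begin{proof}
As $\ell\le1/\min\|g_i\|$, the bound $\ell\tau$ in \eqref{drift} is negligible. Thus $gZ_j\subset Z_j$, and the same holds for $g^{-1}$. The formula follows by summing \eqref{field} along the pseudo-orbit of $q_j$.
\end{proof}

\subsection{A basis of short isometries}

Let $V_m\subset\R^{k(k+1)}$ be the span of the standard parts of the vectors $\theta(g)/|\theta(g)|$, for non-negligible $g\in G$ with $\|g\|\le\delta_m$. These spaces decrease, and they are nonzero by Lemma \ref{size}. Choose $m_0$ such that $V_m=V$ is constant for $m\ge m_0$. Let $v_1,\dots,v_d$ be an orthonormal basis of $V$. Note that $d\le n'$.

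\begin{lemma}\label{basis}
Let $t>0$ be non-negligible, with $t=o(\delta_{m_0})$. There are $b_1,\dots,b_d\in G$ with $\theta(b_i)=tv_i+o(t)$. Every $g\in G$ with $\|g\|=o(\delta_{m_0})$ can be written $g=wg'$, where $w$ is an internal word of length $O(\|g\|/t)$ in the $b_i^{\pm1}$ and $\|g'\|=O(t)$.
\end{lemma}

\begin{proof}
Choose $m\ge m_0$ with $\delta_m=o(t)$. Let $v$ be one of the vectors spanning $V_m=V$, given by an element $h$, and let $\alpha\in\R$. By Lemma \ref{products}, a suitable power of $h$ has coordinates $\alpha tv+o(t)$. Finite products of such powers give the $b_i$, by \eqref{sum}.

Let $h\in G$ satisfy $\|h\|=o(\delta_{m_0})$ and $|\theta(h)|>2\sqrt d\,t$. The direction of $\theta(h)$ is infinitely close to $V$, so $|\langle\theta(h),v_i\rangle|\ge(1-o(1))|\theta(h)|/\sqrt d$ for some $i$. By \eqref{sum}, for the appropriate sign,
$$|\theta(b_i^{\pm1}h)|\le|\theta(h)|-t/(2\sqrt d).$$
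Starting from $g$, multiply repeatedly on the left by the letter which minimizes $|\theta|$, and stop when $|\theta|\le2\sqrt d\,t$. This recursion is internal. During the first $2\sqrt d\,|\theta(g)|/t+1$ steps, its terms lie in $G$ by Lemma \ref{products} and have norm $o(\delta_{m_0})$. So the inequality above applies at each of these steps, and the recursion stops after $O(\|g\|/t)$ of them.
\end{proof}

\subsection{The adjoint representation}

Put $L=H_{m_0+1}$. Let $t>0$ be non-negligible and such that $s=t^{2/3}$ is $o(\delta_{m_0})$. Put $Q=\lfloor s/t\rfloor\asymp t^{-1/3}$. For $r=s,t$, let $G_r=\{g\in G:\|g\|=O(r)\}$. These subgroups are normal in $G$ by \eqref{conj}.

\begin{prop}\label{adjoint}
For each $g\in R(L)$ there is an integer $N$, independent of $t$, such that $\|[g,x]\|=O(sQ^{-1/N})$ for all $x\in G_s$.
\end{prop}

\begin{proof}
The group $G_s/G_t$ is abelian by Lemma \ref{gleason}, since $s^{19/10}=o(t)$. Take $b_1,\dots,b_d$ as in Lemma \ref{basis} at scale $t$, and put
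$$\Lambda=\{\nu\in{}^*\Z^d:|\nu|=O(Q)\},\qquad E(\nu)=b_1^{\nu_1}\cdots b_d^{\nu_d}.$$
Then $E$ induces a homomorphism $\Lambda\to G_s/G_t$. By Lemma \ref{products}, $\|E(\nu)\|\asymp t|\nu|$, so its kernel is $\Z^d$.

This homomorphism is onto. Indeed, by Lemma \ref{basis}, every class is represented by a word of length $O(Q)$ in the $b_i^{\pm1}$. We can sort this word by $O(Q^2)$ transpositions of adjacent letters. Each of them multiplies the word by a conjugate of a commutator of two letters, of norm $O(t^{19/10})$. The total error is $O(Q^2t^{19/10})=o(t)$.

Thus $L$ acts by conjugation on $\Lambda/\Z^d$. For $h\in L$, on any box $|\nu|\le CQ$ with $C$ real, we can choose an internal map $T_h$ such that $hE(\nu)h^{-1}\in E(T_h\nu)\,G_t$. To do so, minimize the norm of the difference over a box of size $C'Q$, with $C'$ real and large. By uniformity, $T_h$ is additive up to a uniformly bounded error. Let $\rho(h)$ be the matrix with columns $T_h(Qe_i)/Q$. Its entries are $O(1)$. We claim that
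\begin{equation}\label{linear}
T_h\nu=\rho(h)\nu+O(1)\qquad(\nu\in\Lambda).
\end{equation}
It is enough to treat $\nu=ae_i$ with $0\le a\le Q$. The function $\psi(a)=T_h(ae_i)-a\rho(h)e_i$ is additive up to $O(1)$ and vanishes at $Q$. Let $|\psi|$ attain its maximum $M$ on $\{0,\dots,Q\}$ at $a$. One of $2a$ and $2a-Q$ lies in this range, and there $|\psi|\ge2M-O(1)$. So $M=O(1)$, which proves \eqref{linear}.

By \eqref{linear}, $\rho(hh')=\rho(h)\rho(h')+O(1/Q)$ and $\rho(1)=1+O(1/Q)$. Hence $\rho$ defines a homomorphism $L\to\GL_d(B)$, where $B$ is the $\R$-algebra of numbers that are $O(1)$, modulo the ideal of those that are $O(1/Q)$. Lemma \ref{null} (i) gives $\rho(g)=1+O(Q^{-1/N})$, where $N$ depends only on $g$, $L$ and $n$. If $x\in E(\nu)G_t$, then $[g,x]\in E(T_g\nu-\nu)G_t$. So its norm is $O(tQ^{1-1/N})=O(sQ^{-1/N})$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{chain}]
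Let $g,h\in R(L)$, and let $N$ be given by Proposition \ref{adjoint} for $g$. We have $\|h\|=O(\delta_{m_0+1})=o(\delta_{m_0})$. By Lemma \ref{basis} at scale $s$, we can write $h=x_1\cdots x_\ell$ with $x_i\in G_s$ and $\ell=O(1/s)$, in such a way that all partial products lie in $G$. Then
$$[g,h]=\prod_{i=1}^\ell\,(x_1\cdots x_{i-1})\,[g,x_i]\,(x_1\cdots x_{i-1})^{-1}.$$
By Proposition \ref{adjoint} and \eqref{conj}, we get $\|[g,h]\|=O(Q^{-1/N})=O(t^{1/(3N)})$.

For every large $m$ we may take $t=\delta_m^{3N}$, which is not negligible. So $\|[g,h]\|=O(\delta_m)$ for all $m$, that is, $[g,h]$ is negligible. Hence every element of $H_{m_0+2}\subset[R(L),R(L)]$ is negligible. This contradicts Lemma \ref{size}.
\end{proof}

\section{Consequences for groups and manifolds}\label{conseq}

\emph{We deduce the statements of the introduction. We use Chou's theorem \cite{Ch}: a finitely generated elementary amenable group of subexponential growth is virtually nilpotent.}

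\begin{proof}[Proof of Theorem \ref{main}]
The kernel of the action is elementary amenable, so we may assume that $\Gamma\subset\Isom(X)$. Take $X_i=X$ and embed $\Gamma$ diagonally in $\I$. A finitely generated subgroup which fixes a point $(x_i)$ of $\X$ fixes $x_i$ for $\omega$-almost all $i$. So it is elementary amenable. Theorem \ref{ultra} gives the first assertion, and Chou's theorem gives the second.
\end{proof}

\begin{proof}[Proof of Corollary \ref{manifolds}]
An amenable subgroup acts freely on the universal cover, so it is elementary amenable. It is torsion-free and has cohomological dimension at most $n$. Its Hirsch length is therefore at most $n$ \cite{Hi}. A torsion-free elementary amenable group of finite Hirsch length is virtually solvable \cite{HL}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{margulis}]
We may assume that $S$ is symmetric and contains $1$. The elements of $S^m$ move $x$ by at most $m\max_sd(x,sx)$. Hence
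$$\Ent(\langle S\rangle,S)\le\Ent(\Gamma,X)\cdot\max_{s\in S}d(x,sx)$$
for every $x$, and $\langle S\rangle$ has subexponential growth. Point stabilizers are finite because the entropy is finite. Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finitary}]
Otherwise there are groups $\Gamma_i=\langle S_i\rangle$, not virtually nilpotent, acting freely on spaces $X_i$ of dimension $\le n$, with $\#S_i^m\le v(m)$ for $m\le i$. The ultraproduct $S$ of the sets $S_i$ is finite, and $\#S^m\le v(m)$ for all $m$. The group $\Gamma=\langle S\rangle\subset\I$ acts freely on $\X$. By Theorem \ref{ultra} and Chou's theorem it is virtually nilpotent, hence finitely presented. Its finitely many defining relations hold in $\Gamma_i$ for $\omega$-almost all $i$. These $\Gamma_i$ are then quotients of $\Gamma$, a contradiction.
\end{proof}

\section{Examples and counter-examples}\label{examples}

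\emph{The following classical examples show the role of the hypotheses and the limits of the conclusions.}

\subsection{On the hypotheses}

\emph{Finite dimension.} Every countable amenable group acts properly on a Hilbert space \cite{BCV}. This includes the groups of intermediate growth, so Theorem \ref{main} fails in infinite dimension.

\smallskip\noindent
\emph{Finite entropy.} Let $(M,g)$ be a closed hyperbolic surface. The metric $dt^2+e^{2t}g$ on $\R\times M$ is complete and has curvature $\le-1$. On the universal cover, the displacement of each element of $\pi_1(M)$ tends to $0$ as $t\to-\infty$. So the entropy hypothesis cannot be removed from Corollary \ref{margulis}.

\subsection{On the conclusions}

The integer Heisenberg group acts freely and properly on the complex hyperbolic plane, and there are lattices of ${\rm Sol}$ which do so on $\mathbf H^2\times\mathbf H^2$. So ``nilpotent'' cannot be replaced by ``abelian'' in Theorem \ref{main}, nor ``solvable'' by ``nilpotent'' in Corollary \ref{manifolds}. The lamplighter group $A_5\wr\Z$ acts properly on a product of two locally finite trees. So, in the presence of torsion, the groups of Theorem \ref{main} need not be virtually solvable.

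\section{Appendix: about ${\rm CAT}(0)$ spaces}

Let $Y$ be a complete ${\rm CAT}(0)$ space. We use freely the convexity of the distance, the monotonicity of comparison angles and the first variation formula \cite[II.1--II.3]{BH}, as well as the following facts.

\begin{itemize}
\item[(A1)] A pointed ultralimit of complete ${\rm CAT}(0)$ spaces of dimension $\le n$ is a complete ${\rm CAT}(0)$ space of dimension $\le n$ (\cite[Lemma 11.1]{Ly}; see also \cite{CL}).

\item[(A2)] If $Y$ has finite dimension, an amenable group acting on $Y$ fixes a point at infinity or preserves a flat, possibly a point \cite[Theorem 1.6]{CL}.

\item[(A3)] The \emph{parallel set} of a $k$-flat is the union of the flats parallel to it. It is closed and convex, and splits as $\R^k\times Y'$ \cite[II.2.12--II.2.14]{BH}. For a line, it is the zero set of the sum of the two Busemann functions normalized at a point of the line. An isometry with bounded displacement on the flat preserves the parallel set and its splitting. Its action on $\R^k$ has bounded displacement, so it is a translation.

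\item[(A4)] A continuous, convex and coercive function on $Y$ attains its minimum. A positive combination of squared distances to finitely many points has a unique minimizer, which lies in their closed convex hull and depends continuously on the weights. A group with a bounded orbit fixes a point in the closed convex hull of this orbit \cite[II.2.8]{BH}.
\end{itemize}

\end{document}
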